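\documentclass[twoside]{article}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\proten}{{\widehat{\otimes}}}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cb}{\mathrm{cb}}

\begin{document}

\large
\title{Ultrapowers and the similarity degree of operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the possible values of Pisier's similarity degree. We show that every C$^*$-algebra has length at most three, with constant one. Thus $\|\phi\|_{\cb}\leq\|\phi\|^3$ for every bounded homomorphism $\phi$ from a C$^*$-algebra to $\mc B(H)$, and every non-nuclear C$^*$-algebra has degree exactly three. This is the sharp form of Kadison's similarity conjecture, whose qualitative form was proved recently. It also gives the best constant, $3/2$, in the estimate for the distance to a commutant. The factorisations are found in an ultrapower, by comparing tensors of large rank in the projective norm. Finally, we show that every positive integer is the degree of some non-self-adjoint operator algebra, which answers a question of Pisier.
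\end{abstract}

\section{Introduction}

Given a unital operator algebra $\mc A$, we can ask whether every bounded unital homomorphism $\phi:\mc A\rightarrow\mc B(H)$ is completely bounded. When $\mc A$ is a C$^*$-algebra, Haagerup showed in \cite{Haa} that $\phi$ is completely bounded exactly when it is similar to a $*$-homomorphism, so this is the similarity problem of Kadison \cite{Kad}. In \cite{P1}, Pisier proved that a positive answer for $\mc A$ forces an estimate $\|\phi\|_{\cb}\leq K\|\phi\|^\alpha$, with $K$ and $\alpha$ independent of $\phi$. The least possible $\alpha\geq1$ is the \emph{similarity degree} $d(\mc A)$. It is an integer, and it equals the \emph{length} of $\mc A$: the number of diagonal matrices over $\mc A$ which, interlaced with scalar matrices, are needed to factorise any matrix over $\mc A$ with control of the norms.

Nuclear C$^*$-algebras have degree at most $2$ (see \cite{Bun,C1}), and Pisier proved the converse in \cite{P4}. The bound $3$ was obtained in \cite{Haa} for C$^*$-algebras without tracial states, and by Christensen in \cite{C3} for II$_1$ factors with property $\Gamma$, improving the bound $5$ of \cite{P2}. For $\mc Z$-stable algebras, see \cite{JW,QS}. Kadison's conjecture itself has recently been proved by OpenAI in \cite{OA}, together with the existence of a universal hyperreflexivity constant for von Neumann algebras. Combined with \cite{P1}, this shows that the degrees of C$^*$-algebras have some finite upper bound. As far as we know, its value has remained open, as has the degree of a free group factor. So has Pisier's question of whether operator algebras can have arbitrarily large finite degree, or indeed any finite degree greater than $3$ (see \cite{P1,P3}).

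We shall settle these problems. Every bounded homomorphism from a C$^*$-algebra to $\mc B(H)$ satisfies $\|\phi\|_{\cb}\leq\|\phi\|^3$, so every non-nuclear C$^*$-algebra has degree $3$ (Theorem~\ref{main} and Corollary~\ref{degree}). Among general operator algebras, every positive integer occurs as a degree (Theorem~\ref{all}). Our proof uses no result of \cite{OA}, and so it reproves Kadison's conjecture, but the credit for that statement belongs to \cite{OA}. We do not claim that all our ingredients are absent from that work. Our contribution for C$^*$-algebras is the optimal exponent and constant.

Our argument has some resemblance to Daws's study of ultrapowers of Banach algebras in \cite{Daws}. There, an estimate on a tensor over an ultrapower is brought down to the original algebra by using uniform control of the number of terms in the tensor. It is also shown there, following Read, that such control fails for the flat tensors $n^{-1}\sum_{j\leq n}e_j\otimes\ol{e_j}$, which have projective norm one but small operator norm. We work with factorisations rather than approximate diagonals: we find a finite factorisation over an ultrapower, and bring it down with the same scalar matrices. The ultrapower is now the tracial one, where Popa's theorem \cite{Popa} supplies free independence. Flat tensors then appear twice. Our factorisation comes from showing that a certain random tensor is close, in the projective norm, to a flat one, and a flat tensor is the witness for the lower bound in Theorem~\ref{all}.

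Here is the mechanism. If $g$ is a Haar unitary matrix over a II$_1$ factor, then $b=L^{-1/2}\sum_{k=1}^Lg^k$ is nearly supported on a projection of small trace. Hence, for a free column $z$, the columns $bz$ and $b^*z$ nearly agree up to right multiplication by a single element of the factor. This accounts for one diagonal matrix. To factorise a unitary matrix $x$, we arrange that positive powers of $g$ begin with a random word, while negative powers begin with $x$ followed by a random word. Each of the two columns then costs one more diagonal matrix, provided that repeated occurrences of one random word behave like independent words. We achieve this by making the lengths of the words random as well.

\subsection{Notation and background}

We write $\M_{n,m}(\mc A)$ for the $n\times m$ matrices over $\mc A$, with the operator norm, and $\M_n(\mc A)$ when $m=n$. Inner products are written $[\cdot,\cdot]$, and are linear in the first variable. For a Hilbert space $H$, we identify the projective tensor product $H\proten\ol H$ with the trace class, so that $\xi\otimes\ol\eta$ is the operator $\zeta\mapsto[\zeta,\eta]\xi$, and the projective norm $\|\cdot\|_\pi$ is the trace norm.

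Let $\mc N$ be a von Neumann algebra with a faithful normal tracial state $\tau$. For a rectangular matrix $a$ over $\mc N$, and $p=1,2$, we set $\|a\|_p=(\Tr\otimes\tau)(|a|^p)^{1/p}$, where $\Tr$ is \emph{not} normalised. We regard columns of height $n$ as vectors in $L^2(\mc N)^n$. A unitary $u$ is \emph{Haar} when $\tau(u^k)=0$ for all $k\not=0$. For free independence, we refer to \cite{VDN}.

\begin{lemma}\label{ps}
Let $a$ and $b$ be matrices over $\mc N$ with the same number of rows. There is a contractive matrix $u$ over $\mc N$ with $\|au-b\|_2^2\leq\|aa^*-bb^*\|_1$. The analogous statement holds for two Hilbert--Schmidt operators with the same codomain.
\end{lemma}
\begin{proof}
Take polar decompositions $a=|a^*|v$ and $b=|b^*|w$, and let $u=v^*w$. Then $au-b=(|a^*|-|b^*|)w$. Now apply the Powers--St{\o}rmer inequality $\|h-k\|_2^2\leq\|h^2-k^2\|_1$, valid for $h,k\geq0$ (see \cite{PS,HaaSF}).
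\end{proof}

\section{Basics of factorisations}

Let $\mc A$ be a C$^*$-algebra, not necessarily unital. Following Pisier, for $x\in\M_n(\mc A)$ we set
\[ \|x\|_{(3)}=\inf\Big\{\prod_{i=0}^3\|\alpha_i\|\prod_{i=1}^3\|D_i\| :
x=\alpha_0D_1\alpha_1D_2\alpha_2D_3\alpha_3\Big\}, \]
where the $\alpha_i$ are rectangular scalar matrices and the $D_i$ are diagonal matrices over $\mc A$, all of finite size. Taking direct sums of factorisations shows that this is a norm. Each $a\in\mc A$ is a product of three elements of norm $\|a\|^{1/3}$, and so $\|x\|\leq\|x\|_{(3)}\leq n^2\|x\|$.

To pass from factors to general algebras without losing a constant, we work with factorisations of a special shape.

\begin{definition}
A \emph{flat row} is a block matrix $\Gamma=N^{-1/2}(D_1\ \cdots\ D_N)$, where each $D_k\in\M_n(\mc A)$ is a diagonal contraction. Let $\mc R_n(\mc A)$ be the set of products $\Gamma\alpha$, where $\Gamma$ is a flat row and $\alpha$ is a rectangular scalar contraction. Let $\mc F_n(\mc A)\subseteq\M_n(\mc A)$ be the set of products $RDR'^*$, where $R,R'\in\mc R_n(\mc A)$ and $D$ is a diagonal contraction over $\mc A$.
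\end{definition}

As $\Gamma=N^{-1/2}(I\ \cdots\ I)\diag(D_1,\dots,D_N)$, each $x\in\mc F_n(\mc A)$ has $\|x\|_{(3)}\leq1$. Notice that the upper left $n\times n$ corner of a member of $\mc F_{2n}(\mc A)$ lies in $\mc F_n(\mc A)$. Also, if $\sigma$ is a non-degenerate $*$-representation of $\mc A$, then Kaplansky's density theorem shows that $\sigma(\mc F_n(\mc A))$ is weak$^*$-dense in $\mc F_n(\sigma(\mc A)'')$. Here, and below, maps are applied to matrices entrywise.

\begin{lemma}\label{glue}
Let $p_1,\dots,p_m$ be orthogonal central projections in a von Neumann algebra $\mc M$, and let $x_1,\dots,x_m\in\mc F_n(\mc M)$. Then $\sum_ip_ix_i\in\mc F_n(\mc M)$.
\end{lemma}
\begin{proof}
We can take the direct sum of the middle diagonal matrices, so it suffices to show that $(p_1R_1\ \cdots\ p_mR_m)\in\mc R_n(\mc M)$ when each $R_i\in\mc R_n(\mc M)$. Write $R_i=N^{-1/2}\sum_{k=1}^ND_{i,k}\alpha_{i,k}$, where $\sum_k\alpha_{i,k}^*\alpha_{i,k}\leq I$. By repeating terms and rescaling, we may use the same $N$ for every $i$. With $\zeta$ a primitive $m$th root of unity, and $1\leq j\leq m$, set
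\[ D'_{k,j}=\sum_i\zeta^{ij}p_iD_{i,k},\qquad
\beta_{k,j}=m^{-1/2}\big(\zeta^{-j}\alpha_{1,k}\ \ \zeta^{-2j}\alpha_{2,k}\ \cdots\ \zeta^{-mj}\alpha_{m,k}\big). \]
Each $D'_{k,j}$ is a diagonal contraction. Summing first over $j$, we see that $\sum_{k,j}\beta_{k,j}^*\beta_{k,j}\leq I$, and that $(Nm)^{-1/2}\sum_{k,j}D'_{k,j}\beta_{k,j}=(p_1R_1\ \cdots\ p_mR_m)$.
\end{proof}

The factorisations in the next result are known (compare \cite{P2}). We need only check their shape.

\begin{proposition}\label{easy}
Let $\mc M$ be a factor which is not of type II$_1$. Then $\mc F_n(\mc M)$ is the closed unit ball of $\M_n(\mc M)$.
\end{proposition}
\begin{proof}
Let $x=(x_{ij})$ be a contraction. If $\mc M$ is a matrix algebra, then $L^2(\mc M)$ has an orthonormal basis of unitaries $u_1,\dots,u_N$. Let $\Gamma=N^{-1/2}(u_1I\ \cdots\ u_NI)$. The columns of $N^{1/2}\Gamma$ form an orthonormal basis of $L^2(\mc M)^n$. If $\alpha$ is the matrix of left multiplication by $x$ in this basis, then $x\Gamma=\Gamma\alpha$, and so $x=\Gamma\alpha\Gamma^*$.

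Otherwise, $\mc M$ contains isometries $v_1,\dots,v_n$ with orthogonal ranges. Let $\zeta$ be a primitive $n$th root of unity, and let $R$ have entries $R_{ik}=n^{-1/2}\zeta^{ik}v_i^*$, so that $R\in\mc R_n(\mc M)$. The elements $a_k=\sum_{i,j}\zeta^{(j-i)k}v_ix_{ij}v_j^*$ are contractions, and $x=R\diag(a_1,\dots,a_n)R^*$.
\end{proof}

\section{Tensor products and freeness}

Throughout this section, $\mc N$ is a von Neumann algebra with a faithful normal tracial state $\tau$, and $H=L^2(\mc N)$. Let $\mc C$ be the closed convex hull, in $H\proten\ol H$, of the tensors $u\otimes\ol u$ with $u\in\mc N$ unitary. Every member of $\mc C$ has trace one. We regard elements of $H^n\proten\ol{H^n}$ as $n\times n$ matrices over $H\proten\ol H$. The following turns an estimate on tensors into a factorisation.

\begin{lemma}\label{tensor}
Let $\Xi\in\M_{n,m}(\mc N)$ have columns $\xi_1,\dots,\xi_m$, and suppose that
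\[ \Big\|\sum_k\xi_k\otimes\ol{\xi_k}-\diag(\rho_1,\dots,\rho_n)\Big\|_\pi<\epsilon \]
for some $\rho_1,\dots,\rho_n\in\mc C$. Then $\|\Xi-R\|_2<\epsilon^{1/2}$ for some $R\in\mc R_n(\mc N)$.
\end{lemma}
\begin{proof}
We may suppose that $\rho_j=N^{-1}\sum_{k=1}^Nu_{j,k}\otimes\ol{u_{j,k}}$ for unitaries $u_{j,k}$, with $N$ independent of $j$. Let $\Gamma$ be the flat row with blocks $D_k=\diag(u_{1,k},\dots,u_{n,k})$. Regard $\Gamma$ and $\Xi$ as Hilbert--Schmidt operators $a:\mathbb C^{nN}\rightarrow H^n$ and $b:\mathbb C^m\rightarrow H^n$, which send the basis vectors to the columns. Then $aa^*=\diag(\rho_1,\dots,\rho_n)$ and $bb^*=\sum_k\xi_k\otimes\ol{\xi_k}$. Lemma~\ref{ps} gives a scalar contraction $\alpha$ with $\|\Gamma\alpha-\Xi\|_2^2<\epsilon$.
\end{proof}

\subsection{Ultrapowers}

Let $\mc M$ be a II$_1$ factor with separable predual, and let $\mc U$ be a non-principal ultrafilter on $\mathbb N$. The \emph{tracial ultrapower} $\mc M^{\mc U}$ is the algebra of bounded sequences in $\mc M$, modulo those with $\lim_{i\rightarrow\mc U}\|a_i\|_2=0$. It is a II$_1$ factor containing $\mc M$.

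Popa proved in \cite{Popa} that $\mc M^{\mc U}$ contains a Haar unitary $u$ which is free from $\mc M$. The algebras $u^k\mc Mu^{-k}$, for $k\geq0$, are then free. Choosing a Haar unitary in each of these for $k\geq1$, we obtain infinitely many Haar unitaries which, together with $\mc M$, form a free family.

\begin{lemma}\label{descend}
Let $x\in\M_n(\mc M)$ lie in the $\|\cdot\|_1$-closure of $\mc F_n(\mc M^{\mc U})$. Then $x$ lies in the weak$^*$-closure of $\mc F_n(\mc M)$.
\end{lemma}
\begin{proof}
An element $y\in\mc F_n(\mc M^{\mc U})$ is built from finitely many contractions in $\mc M^{\mc U}$ and two scalar matrices. Represent each contraction by a sequence of contractions in $\mc M$, and leave the scalar matrices unchanged. This represents $y$ by a sequence $(y_i)$ in $\mc F_n(\mc M)$, and $\|x-y\|_1=\lim_{i\rightarrow\mc U}\|x-y_i\|_1$. On bounded sets, $\|\cdot\|_1$-convergence implies weak$^*$-convergence.
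\end{proof}

We now record the standard calculations with free unitaries which we shall need. For the rest of this section, let $\mc N_0\subseteq\mc N$ be a von Neumann subalgebra, and let $t_1,t_2,\dots$ be Haar unitaries such that $\mc N_0,t_1,t_2,\dots$ are free. We call the elements $t_j^{\pm1}$ \emph{letters}. A sequence of letters $(s_1,\dots,s_k)$ is \emph{reduced} if $s_{i+1}\not=s_i^{-1}$ for all $i$.

\begin{lemma}\label{free}
Let $w=y_0s_1y_1\cdots s_ky_k$ and $w'=y'_0s'_1y'_1\cdots s'_ly'_l$, where $y_i,y_i'\in\mc N_0$, and both sequences of letters are reduced (possibly empty). If the sequences differ, then $[w,w']=0$. If they agree, then $[w,w']=\prod_{i=0}^k[y_i,y'_i]$.

Furthermore, if $s$ is a letter and $c\in\mc N_0$ is unitary, then $sc$ is a Haar unitary free from $\mc N_0$.
\end{lemma}
\begin{proof}
Consider any product $a_0s_1a_1\cdots s_ma_m$ with $m\geq1$ and $a_i\in\mc N_0$, in which $\tau(a_i)=0$ whenever $s_{i+1}=s_i^{-1}$. Split each $a_i$ into a scalar and an element of trace zero. This gives a sum of alternating products of trace-zero elements of $\mc N_0$ and non-trivial reduced words in the letters. So the product has trace zero.

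Apply this to $w'^*w$, after splitting the middle term $y_0'^*y_0$ in the same way. If just one of $k,l$ is zero, then the trace vanishes. If $k,l\geq1$, then only the scalar part $[y_0,y_0']$ can contribute, and only when $s_1=s_1'$. The first claim follows by induction. The same observation applies to alternating products of non-zero powers of $sc$ and trace-zero elements of $\mc N_0$, which gives the second claim.
\end{proof}

\subsection{Random words}

A \emph{monomial of degree $m\geq1$}, in unitary variables $w=(w_i)$, is a formal expression
\[ f(w)=w_{i_1}^{e_1}y_1w_{i_2}^{e_2}y_2\cdots y_{m-1}w_{i_m}^{e_m}, \]
where $i_1,\dots,i_m$ are \emph{distinct}, each $e_k=\pm1$, and each $y_k\in\mc N_0$. Its \emph{pattern} is the sequence $((i_1,e_1),\dots,(i_m,e_m))$. If $f'$ has the same pattern as $f$, and coefficients $y_k'$, we set $\kappa(f,f')=\prod_k[y_k,y_k']$. If the patterns differ, we set $\kappa(f,f')=0$. The kernel $\kappa$ is positive semi-definite.

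The next result is the main step. For suitable random unitaries, second moments see the coefficients of a monomial only through $\kappa$, and they do not see that two different patterns involve the same variables. The idea of hiding a fixed tensor factor at a random place among many identical ones is that of the convex-split lemma in quantum information theory, see \cite{ADJ}.

\begin{proposition}\label{words}
Fix a finite set of monomials, in finitely many variables $(w_i)$, and let $\epsilon>0$. There are random unitaries $w_i\in\mc N$, defined on a countable probability space, and $\rho_1,\rho_2,\ldots\in\mc C$, such that:
\begin{enumerate}
\item with probability at least $1-\epsilon$, the $w_i$ are Haar unitaries which, together with $\mc N_0$, form a free family;
\item for $f,f'$ in the given set, with $f$ of degree $m$,
\[ \big\|\E\big(f(w)\otimes\ol{f'(w)}\big)-\kappa(f,f')\rho_m\big\|_\pi<\epsilon. \]
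\end{enumerate}
\end{proposition}
\begin{proof}
Choose a finite non-empty set $A$ of unitaries in $\mc N_0$, closed under adjoints, whose linear span $F\subseteq H$ contains all the coefficients of our monomials. Then $\theta=|A|^{-1}\sum_{a\in A}a\otimes\ol a$ is a positive invertible operator on $F$, of trace one.

Let $0<\gamma<1$ and $q\in\mathbb N$, and set $T=\{t_j^{\pm1}:j\leq q\}$. Let the $w_i$ be independent copies of
\[ \zeta\, s_1a_1s_2a_2\cdots a_{l-1}s_l. \]
Here $\Prob(l=j)=(1-\gamma)\gamma^{j-1}$ for $j\geq1$, the scalar $\zeta$ is a uniformly chosen fourth root of unity, the $s_k$ are uniform in $T$, the $a_k$ are uniform in $A$, and all choices are independent. Let $\rho_m=\E(u\otimes\ol u)\in\mc C$, where $u=s_1a_1\cdots a_{\Lambda-1}s_\Lambda$ is formed in the same way, with $\Lambda$ a sum of $m$ independent copies of $l$. We shall take $\gamma$ close to $1$, and then $q$ large.

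For fixed $\gamma$, the probability that some generator $t_j$ is used twice among the words $w_i$ tends to $0$ as $q\rightarrow\infty$. Suppose that none is. Then $w_i=sc$, where $s$ is its first letter and $c$ is a unitary in the von Neumann algebra generated by $\mc N_0$ and the remaining generators. That algebra contains the other words, and by Lemma~\ref{free}, $w_i$ is Haar and free from it. This proves (1).

Now fix $f$ and $f'$. Averaging over the scalars $\zeta$ shows that the expectation in (2) vanishes unless $f$ and $f'$ involve the same variables with the same exponents. In all other cases $\kappa(f,f')=0$ as well. As $w_i^*$ has the same distribution as $w_i$, we may hence suppose that
\[ f(w)=w_1y_1w_2\cdots y_{m-1}w_m,\qquad
f'(w)=w_{\nu(1)}y'_1w_{\nu(2)}\cdots y'_{m-1}w_{\nu(m)} \]
for some permutation $\nu$. The scalars $\zeta$ now cancel, and we omit them. Write $\kappa=\kappa(f,f')$.

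Let $\mathbf l=(l_1,\dots,l_m)$ be the lengths of the words, and let $\Lambda$ be their sum. The \emph{cuts} of $\mathbf l$ are the numbers $l_1+\cdots+l_k$ for $1\leq k<m$. As the lengths are geometric, given $\Lambda$, the cuts form a uniformly distributed subset of $\{1,\dots,\Lambda-1\}$ of size $m-1$. Set
\[ K_\Lambda=\ell^2(T)^{\otimes\Lambda}\otimes F^{\otimes(\Lambda-1)},\qquad
\omega_\Lambda=|T|^{-\Lambda}I\otimes\theta^{\otimes(\Lambda-1)}, \]
so that $\omega_\Lambda$ is a positive operator of trace one on the Hilbert space $K_\Lambda$. Define $V_\Lambda:K_\Lambda\rightarrow H$ by
\[ V_\Lambda(\delta_{s_1}\otimes\cdots\otimes\delta_{s_\Lambda}\otimes c_1\otimes\cdots\otimes c_{\Lambda-1})
=s_1c_1s_2\cdots c_{\Lambda-1}s_\Lambda \]
when $(s_k)$ is reduced, and let $V_\Lambda$ vanish on such a tensor otherwise. By Lemma~\ref{free}, $V_\Lambda$ is a contraction.

Writing out $f(w)$ and $f'(w)$ letter by letter gives elementary tensors $\chi,\chi'\in K_\Lambda$. Off an event whose probability tends to $0$ as $q\rightarrow\infty$, we have $V_\Lambda\chi=f(w)$ and $V_\Lambda\chi'=f'(w)$, and all of these vectors are uniformly bounded. Similarly $\|\rho_m-\E(V_\Lambda\omega_\Lambda V_\Lambda^*)\|_\pi\rightarrow0$. It therefore suffices to make
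\begin{equation}\label{target}
\E\,\big\|\E(\chi\otimes\ol{\chi'}\mid\Lambda)-\kappa\omega_\Lambda\big\|_\pi
\end{equation}
small.

Fix $\Lambda$, and write $\omega=\omega_\Lambda$. Let $\chi''$ be $\chi$ with each $y_k$ replaced by $y'_k$. Then $\chi'=U_{\mathbf l}\chi''$, where the unitary $U_{\mathbf l}$ depends only on $\mathbf l$ and $\nu$. It permutes the factors $F$ among themselves, and permutes the factors $\ell^2(T)$ by the permutation $\nu_{\mathbf l}$ which sends the position of a letter in $f(w)$ to its position in $f'(w)$. Let $W_{\mathbf l}$ act as $\theta^{-1}(y_k\otimes\ol{y_k'})$ on the factor $F$ at the $k$th cut, for each $k$, and as the identity on all other factors. By independence, $\E(\chi\otimes\ol{\chi''}\mid\mathbf l)=\omega W_{\mathbf l}$, and so
\[ \E(\chi\otimes\ol{\chi'}\mid\mathbf l)-\kappa\omega=\omega Z_{\mathbf l},\qquad\text{where}\quad
Z_{\mathbf l}=W_{\mathbf l}U_{\mathbf l}^*-\kappa I. \]
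We have $\|Z_{\mathbf l}\|\leq C$, where $C$ depends only on $f$, $f'$ and $A$. Let $Z=\E(Z_{\mathbf l}\mid\Lambda)$, and let $\mathbf l'$ be an independent copy of $\mathbf l$, given $\Lambda$. By the Cauchy--Schwarz inequality for the Hilbert--Schmidt norm,
\begin{equation}\label{cs}
\|\omega Z\|_\pi^2\leq\Tr(\omega)\Tr(\omega ZZ^*)
=\E\big(\Tr(\omega Z_{\mathbf l}Z_{\mathbf l'}^*)\mid\Lambda\big).
\end{equation}

Suppose that $\mathbf l$ and $\mathbf l'$ have no cut in common. If $\nu$ is the identity, then $U_{\mathbf l}=U_{\mathbf l'}=I$ and $\Tr(\omega W_{\mathbf l})=\Tr(\omega W_{\mathbf l'})=\kappa$. As $W_{\mathbf l}$ and $W_{\mathbf l'}$ act on different factors, $\Tr(\omega W_{\mathbf l}W_{\mathbf l'}^*)=|\kappa|^2$. Thus $\Tr(\omega Z_{\mathbf l}Z_{\mathbf l'}^*)=0$.

If $\nu$ is not the identity, then $\kappa=0$, and $\nu_{\mathbf l}$ is not the identity. So $\nu_{\mathbf l}(i+1)\not=\nu_{\mathbf l}(i)+1$ for some $i$. This $i$ is a cut of $\mathbf l$, hence not a cut of $\mathbf l'$, and it follows that $\nu_{\mathbf l}\not=\nu_{\mathbf l'}$. Thus $\omega Z_{\mathbf l}Z_{\mathbf l'}^*=|T|^{-\Lambda}P\otimes G$, where $P$ is a non-trivial permutation of the factors of $\ell^2(T)^{\otimes\Lambda}$, and $\|G\|_\pi\leq C^2$. As $0\leq\Tr(P)\leq|T|^{\Lambda-1}$, we get $|\Tr(\omega Z_{\mathbf l}Z_{\mathbf l'}^*)|\leq C^2/|T|$.

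Given $\Lambda$, the probability that $\mathbf l$ and $\mathbf l'$ share a cut is at most $m^2/\Lambda$, and in that case we use the bound $C^2$. By (\ref{cs}), the quantity (\ref{target}) is at most
\[ C\big(m^2\,\E(\Lambda^{-1})+(2q)^{-1}\big)^{1/2}. \]
As $\E(\Lambda^{-1})\rightarrow0$ when $\gamma\rightarrow1$, and there are only finitely many pairs $f,f'$, the proof is complete.
\end{proof}

\section{Factors of type II$_1$}

We first show that inserting a free column hardly changes $bb^*$, when $b$ is a long sum of powers of a Haar unitary.

\begin{lemma}\label{flip}
Let $\mc N_1\subseteq\mc N$ be a von Neumann subalgebra, and let $z$ be a column of Haar unitaries $z_1,\dots,z_n$ such that $\mc N_1,z_1,\dots,z_n$ are free. Then $\|az\|_2=\|a\|_2$ for every matrix $a$ over $\mc N_1$ with $n$ columns. If $g\in\M_n(\mc N_1)$ is a unitary with $(\Tr\otimes\tau)(g^k)=0$ for $k\not=0$, and $b=L^{-1/2}\sum_{k=1}^Lg^k$, then
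\[ \|bzz^*b^*-bb^*\|_1\leq3n^2L^{-1/6}. \]
\end{lemma}
\begin{proof}
The first claim is immediate from Lemma~\ref{free}. The $(k,l)$ entry of $\Delta=bzz^*b^*-bb^*$ is $\sum_{i\not=j}b_{ki}z_iz_j^*b_{lj}^*$, so the same lemma gives $\|\Delta\|_2\leq\|b\|_2^2=n$.

Let $\delta=L^{-1/3}$, and let $P$ be the spectral projection of $g$ for the arc $\{e^{it}:|t|\leq\pi\delta\}$. The spectral distribution of $g$ is uniform, so $\|P\|_2^2=n\delta$, and hence $\|P\Delta\|_1\leq n^{3/2}L^{-1/6}$. Off this arc, $|\sum_{k=1}^Le^{ikt}|\leq|\sin(t/2)|^{-1}\leq\delta^{-1}$, so that $\|(1-P)b\|_2\leq n^{1/2}L^{-1/6}$. By the first claim,
\[ \|(1-P)\Delta\|_1\leq\|(1-P)bz\|_2\|bz\|_2+\|(1-P)b\|_2\|b\|_2\leq2nL^{-1/6}. \]
Adding the two estimates gives the result.
\end{proof}

\begin{theorem}\label{factor}
Let $\mc M$ be a II$_1$ factor with separable predual. Then $\mc F_n(\mc M)$ is weak$^*$-dense in the closed unit ball of $\M_n(\mc M)$.
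\end{theorem}
\begin{proof}
Every contraction in $\M_n(\mc M)$ is a corner of a unitary in $\M_{2n}(\mc M)$. So we may suppose that $n$ is even, and need only approximate a unitary $x\in\M_n(\mc M)$.

In $\mc N=\mc M^{\mc U}$, choose Haar unitaries $v,z_1,\dots,z_n,t_1,t_2,\dots$ which, together with $\mc M$, form a free family. Let $\mc N_0$ be generated by $\mc M,v,z_1,\dots,z_n$. Let $z$ be the column $(z_j)$, and let $X=(x_{ij}v)$, a unitary matrix. The set $\mc F_n(\mc N)$ is invariant under multiplying all entries on the right by $v^*$. By Lemma~\ref{descend}, it is thus enough to approximate $X$ by members of $\mc F_n(\mc N)$ in the norm $\|\cdot\|_1$.

Let $0<\epsilon<1/2$. The constants implied by $O(\cdot)$ below depend only on $n$. Choose $L$ with $6n^2L^{-1/6}\leq\epsilon^2$. Then choose an integer $Q$ so large that, with $p=Q^{-2/3}$,
\begin{equation}\label{choice}
nL\big((1-p)^Q+L^2Qp^2\big)\leq\epsilon^2.
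\end{equation}

\medskip\noindent\emph{The two columns.}
We use unitary variables $w_0$ and $w_{i,j}$, for $1\leq i\leq Q$ and $1\leq j\leq n/2$. Call a choice $w$ of these in $\mc N$ \emph{good} if they are Haar and, together with $\mc N_0$, form a free family. Define
\[ r_i=\bigoplus_{j=1}^{n/2}\begin{pmatrix}0&w_{i,j}\\-w_{i,j}^*&0\end{pmatrix},\qquad
h=\prod_{i=1}^Q\big(\sqrt{1-p}\,I+\sqrt p\,r_i\big), \]
the product being in increasing order. As $r_i^*=-r_i$ and $r_i^2=-I$, the matrix $h$ is unitary. For an $L$th root of unity $\lambda$, set
\[ g=\lambda hX^*,\qquad b=L^{-1/2}\sum_{k=1}^Lg^k,\qquad
\xi=bzw_0,\qquad \eta=X^*b^*zw_0. \]
Notice that $bb^*=b^*b$, and that the average of $bb^*$ over $\lambda$ is $I$.

Expanding the product gives $h=\sum_Jc_Jr_J$. Here $J$ runs over the subsets of $\{1,\dots,Q\}$, the matrix $r_J$ is the ordered product of the $r_i$ with $i\in J$, and $c_J^2=p^{|J|}(1-p)^{Q-|J|}$. Thus, for $k\geq1$,
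\begin{align}
g^k&=\lambda^k\sum_{J_1,\dots,J_k}c_{J_1}\cdots c_{J_k}\ r_{J_1}X^*r_{J_2}X^*\cdots r_{J_k}X^*,\label{pos}\\
X^*g^{-k}&=\lambda^{-k}\sum_{J_1,\dots,J_k}c_{J_1}\cdots c_{J_k}\ r_{J_1}^*Xr_{J_2}^*X\cdots Xr_{J_k}^*.\label{neg}
\end{align}

Suppose that $w$ is good. We apply Lemma~\ref{free} with coefficients in $\mc M$, and with $v$ and the $w_{i,j}$ as generators. Each entry of a summand in (\ref{pos}) is a sum of words whose letters form $k$ blocks, each followed by $v^{-1}$. The $m$th block has one letter $w_{i,j}^{\pm1}$ for each $i\in J_m$. Such a sequence is reduced and non-empty, and it determines $J_1,\dots,J_k$. Hence $g^k$ has trace zero, and the summands in (\ref{pos}) are orthogonal. Likewise the summands in (\ref{neg}) are orthogonal, the blocks now being separated by $v$.

Let $\mc N_1$ be generated by $\mc M$, $v$ and the $w_{i,j}$. Lemma~\ref{flip} applies to both $g$ and $g^{-1}$. It shows that $\|\xi\|_2=\|\eta\|_2=n^{1/2}$, and that both $\xi\xi^*=bzz^*b^*$ and $(X\eta)(X\eta)^*=b^*zz^*b$ are within $\epsilon^2/2$ of $bb^*$ in the norm $\|\cdot\|_1$. By Lemma~\ref{ps}, there is a contraction $u\in\mc N$, depending on $\lambda$ and $w$, with $\|\xi u-X\eta\|_2\leq\epsilon$. Consequently
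\begin{equation}\label{middle}
\|\xi u\eta^*-bb^*X\|_1\leq\|\xi u-X\eta\|_2\|\eta\|_2+\|X\eta\eta^*X^*-bb^*\|_1=O(\epsilon).
\end{equation}
Applying the first claim of Lemma~\ref{flip} to the rows of $b$ and of $X^*b^*$, we also see that for each $j$,
\begin{equation}\label{rows}
L^{-1}\sum_\lambda\|\xi_j\|_2^2=L^{-1}\sum_\lambda\|\eta_j\|_2^2=1.
\end{equation}

\medskip\noindent\emph{Reduction to monomials.}
Define $\tilde\xi$ and $\tilde\eta$ like $\xi$ and $\eta$, but keeping in (\ref{pos}) and (\ref{neg}) only those terms for which $J_1$ is non-empty and $J_1,\dots,J_k$ are pairwise disjoint. The weights $c_J^2$ are the distribution of a random set which contains each point independently with probability $p$. So, for each $k\leq L$, the squares of the discarded coefficients sum to at most $(1-p)^Q+L^2Qp^2$. For good $w$, orthogonality, Lemma~\ref{flip} and (\ref{choice}) now give
\begin{equation}\label{tilde}
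\|\xi-\tilde\xi\|_2\leq\epsilon,\qquad\|\eta-\tilde\eta\|_2\leq\epsilon.
\end{equation}

As a formal expression in $w$, each entry $\tilde\xi_j$ is a linear combination of monomials with coefficients in $\mc N_0$. Indeed, no variable is repeated, because the sets $J_m$ are disjoint. Each term ends with $w_0$. As $J_1$ is non-empty, each term begins, up to sign, with the non-zero entry in row $j$ of some $r_i$. This first variable, together with its exponent, determines $j$. Hence \emph{no pattern occurs in two different entries of $\tilde\xi$}. The same statements hold for $\tilde\eta$.

\medskip\noindent\emph{The factorisation.}
Apply Proposition~\ref{words} to the finitely many monomials which occur in $\tilde\xi$ and $\tilde\eta$, with a tolerance $\epsilon'>0$ which we may take as small as we wish. Choose $\lambda$ uniformly and independently of $w$. In the resulting countable probability space, take a finite set $\Omega$, of probability at least $1-2\epsilon'$, on which $w$ is good.

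The kernel $\kappa$ vanishes on pairs with different patterns, and it is positive semi-definite on the monomials of each degree. So, for small enough $\epsilon'$, the off-diagonal entries of $\E(\tilde\xi\otimes\ol{\tilde\xi})$ are close to zero, and the diagonal entries are close to non-negative combinations of members of $\mc C$. That is,
\[ \big\|\E\big(\tilde\xi\otimes\ol{\tilde\xi}\big)-\diag(\mu_1\rho'_1,\dots,\mu_n\rho'_n)\big\|_\pi\leq\epsilon \]
for some $\mu_j\geq0$ and $\rho_j'\in\mc C$. The column $\tilde\xi$ is bounded, uniformly over all choices of unitaries $w$. So, again for small enough $\epsilon'$, restricting the expectation to $\Omega$ changes it by at most $\epsilon$. By (\ref{tilde}), we obtain
\begin{equation}\label{cov}
\big\|\E\big(1_\Omega\,\xi\otimes\ol\xi\big)-\diag(\mu_1\rho'_1,\dots,\mu_n\rho'_n)\big\|_\pi=O(\epsilon).
\end{equation}
As $\|\xi\|\leq(nL)^{1/2}$ always, (\ref{rows}) shows that each diagonal entry of the expectation in (\ref{cov}) has trace $1+O(\epsilon)$, provided that $L\epsilon'\leq\epsilon$. Thus $\mu_j=1+O(\epsilon)$, and (\ref{cov}) remains true with every $\mu_j$ equal to $1$. The same argument applies to $\eta$.

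Let $\Xi$ and $\Xi'$ be the matrices with columns $\Prob(\{o\})^{1/2}\xi(o)$ and $\Prob(\{o\})^{1/2}\eta(o)$, respectively, for $o\in\Omega$. By Lemma~\ref{tensor}, there are $R,R'\in\mc R_n(\mc N)$ with
\[ \|\Xi-R\|_2=O(\epsilon^{1/2}),\qquad\|\Xi'-R'\|_2=O(\epsilon^{1/2}). \]
Let $D=\diag(u(o):o\in\Omega)$, so that $\Xi D\Xi'^*=\E(1_\Omega\,\xi u\eta^*)$. We have $\E(bb^*)=I$ and $\|bb^*\|_1\leq nL$, so (\ref{middle}) gives $\|\Xi D\Xi'^*-X\|_1=O(\epsilon)$. Finally, $\|R\|_2$ and $\|\Xi'\|_2$ are at most $n^{1/2}$, and so
\[ \|RDR'^*-X\|_1\leq\|R\|_2\|R'-\Xi'\|_2+\|R-\Xi\|_2\|\Xi'\|_2+O(\epsilon)=O(\epsilon^{1/2}). \]
Since $RDR'^*\in\mc F_n(\mc N)$ and $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\section{The similarity degree}

\subsection{C$^*$-algebras}

It remains to assemble the factors, which we do by central decomposition.

\begin{theorem}\label{main}
Let $\mc A$ be a C$^*$-algebra. Then $\|x\|_{(3)}=\|x\|$ for all $n$ and all $x\in\M_n(\mc A)$.
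\end{theorem}
\begin{proof}
Let $\|x\|\leq1$. Passing to the C$^*$-algebra generated by the entries of $x$, we may suppose that $\mc A$ is separable. By the Hahn--Banach theorem, there is a functional $\mu$ on $\M_n(\mc A)$, contractive for $\|\cdot\|_{(3)}$, with $\mu(x)=\|x\|_{(3)}$. As $\mu$ is bounded for the usual norm, we can write $\mu(y)=[\sigma(y)\xi,\eta]$, where $\sigma$ is a non-degenerate $*$-representation of $\mc A$ on a separable Hilbert space $H$, and $\xi,\eta\in H^n$. As $|\mu|\leq1$ on $\mc F_n(\mc A)$, weak$^*$-density gives
\begin{equation}\label{polar}
|[y\xi,\eta]|\leq1\qquad(y\in\mc F_n(\sigma(\mc A)'')).
\end{equation}

Let $\sigma=\int^\oplus\sigma_t\,dm(t)$ be the central decomposition (see \cite[Section~8.4]{Dix}). Thus the diagonal algebra is the centre of $\sigma(\mc A)''$, and almost every $\sigma_t(\mc A)''$ is a factor with separable predual. Let $(x_k)$ be a norm dense sequence in $\mc F_n(\mc A)$, and let $\epsilon>0$. By Proposition~\ref{easy} and Theorem~\ref{factor}, for almost every $t$, the sequence $(\sigma_t(x_k))$ is weak$^*$-dense in the unit ball of $\M_n(\sigma_t(\mc A)'')$. So there is a least $k=k(t)$ with
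\[ |[\sigma_t(x-x_k)\xi_t,\eta_t]|\leq\epsilon\|\xi_t\|\|\eta_t\|. \]
The function $k(t)$ is measurable. Let $p_j$ be the central projection given by the set $\{t:k(t)=j\}$, and let $y_m=\sum_{j\leq m}p_j\sigma(x_j)$. Integrating, we find that
\[ |[(\sigma(x)-y_m)\xi,\eta]|\leq\epsilon\|\xi\|\|\eta\|+\Big\|\sum_{j>m}p_j\xi\Big\|\|\eta\|. \]
By Lemma~\ref{glue}, (\ref{polar}) applies to $y_m$. Letting $m\rightarrow\infty$ and then $\epsilon\rightarrow0$, we conclude that $\|x\|_{(3)}=\mu(x)\leq1$.
\end{proof}

We shall use two published results. By \cite{Haa}, if $\phi$ is a completely bounded unital homomorphism from a C$^*$-algebra to $\mc B(H)$, then there is an invertible $S$ such that $S^{-1}\phi(\cdot)S$ is a $*$-homomorphism and $\|S\|\|S^{-1}\|=\|\phi\|_{\cb}$. By \cite{P4}, a unital C$^*$-algebra $\mc A$ is nuclear if and only if $d(\mc A)<3$.

\begin{corollary}\label{degree}
Let $\mc A$ be a C$^*$-algebra. Every bounded homomorphism $\phi:\mc A\rightarrow\mc B(H)$ satisfies
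\[ \|\phi\|_{\cb}\leq\|\phi\|^3. \]
If $\mc A$ and $\phi$ are unital, then $S^{-1}\phi(\cdot)S$ is a $*$-homomorphism for some $S$ with $\|S\|\|S^{-1}\|\leq\|\phi\|^3$. A unital C$^*$-algebra has similarity degree $3$ if and only if it is not nuclear.
\end{corollary}
\begin{proof}
If $x=\alpha_0D_1\alpha_1D_2\alpha_2D_3\alpha_3$, then $\phi(x)=\alpha_0\phi(D_1)\alpha_1\phi(D_2)\alpha_2\phi(D_3)\alpha_3$. As $D_i$ is diagonal, $\|\phi(D_i)\|\leq\|\phi\|\|D_i\|$. So $\|\phi(x)\|\leq\|\phi\|^3\|x\|_{(3)}$, and Theorem~\ref{main} applies. The other claims follow from the results just quoted.
\end{proof}

In particular, every II$_1$ factor has degree $3$, as do the full and reduced C$^*$-algebras of every non-amenable discrete group.

\subsection{Derivations}

Let $\mc A\subseteq\mc B(H)$ be a unital C$^*$-algebra, with commutant $\mc A'$. For $y\in\mc B(H)$, define $\delta_y:\mc A\rightarrow\mc B(H)$ by $\delta_y(a)=ya-ay$. Christensen showed that $\|\delta_y\|_{\cb}=2\dist(y,\mc A')$, see \cite{C2}. Kirchberg proved in \cite{Kir} that the derivation problem is equivalent to the similarity problem. The optimality argument below is Pisier's quantitative version of this, from \cite{P1}.

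\begin{corollary}
With notation as above,
\[ \dist(y,\mc A')\leq\tfrac32\|\delta_y\|. \]
If $\mc A$ is not nuclear, then no smaller constant is valid in all unital $*$-representations of $\mc A$.
\end{corollary}
\begin{proof}
Applying the Leibniz rule to a factorisation gives $\|\delta_y(x)\|\leq3\|\delta_y\|\|x\|_{(3)}$. Hence $\|\delta_y\|_{\cb}\leq3\|\delta_y\|$, which is the first claim.

Suppose that $\|\delta_y\|_{\cb}\leq k\|\delta_y\|$ for all $y$, in every unital $*$-representation. Let $\phi$ be a bounded unital homomorphism. Write $\phi=S\sigma(\cdot)S^{-1}$, where $\sigma$ is a $*$-representation and $\|S\|\|S^{-1}\|=\|\phi\|_{\cb}$. By polar decomposition, we may take $S=e^y$ with $y$ self-adjoint. For a unitary $u\in\mc A$, we have $\sigma(u)^*S^2\sigma(u)\leq\|\phi\|^2S^2$. As the logarithm is operator monotone, $\sigma(u)^*y\sigma(u)-y\leq\log\|\phi\|$. Using also $u^*$, and then the Russo--Dye theorem, we get $\|\delta_y\|\leq\log\|\phi\|$ on $\sigma(\mc A)$.

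For $0<t<1$, let $\phi_t=S^t\sigma(\cdot)S^{-t}$. Conjugating by $S^{1-t}$ shows that $\|\phi\|_{\cb}\leq\|\phi\|_{\cb}^{1-t}\|\phi_t\|_{\cb}$, and so
\[ \|\phi\|_{\cb}^t\leq\|\phi_t\|_{\cb}\leq1+t\|\delta_y\|_{\cb}+O(t^2). \]
Letting $t\rightarrow0$ gives $\|\phi\|_{\cb}\leq\|\phi\|^k$. So if $k<3$, then $\mc A$ is nuclear.
\end{proof}

\subsection{General operator algebras}

Without self-adjointness, there is no restriction on the degree. Fix $d\geq1$. Let $(s_{k,i})$, for $1\leq k\leq d$ and $i\in\mathbb N$, be a universal family of contractions, say the direct sum of all families of contractions on $\ell^2$ with this index set. For any family of contractions $T=(T_{k,i})$ on a Hilbert space, the substitution $x\mapsto x(T)$ is then a completely contractive homomorphism on the closed algebra generated by the $s_{k,i}$.

For $0\leq a<b\leq d$, let $E_{ab}$ be the closed linear span of the products $s_{a+1,i_{a+1}}s_{a+2,i_{a+2}}\cdots s_{b,i_b}$. With $(e_{ab})$ the matrix units of $\M_{d+1}$, set
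\[ \mc A_d=\Big\{\lambda1+\sum_{a<b}e_{ab}\otimes x_{ab} : \lambda\in\mathbb C,\ x_{ab}\in E_{ab}\Big\}. \]
This is a separable unital operator algebra, on which the coordinate maps $\lambda$ and $x_{ab}$ are completely contractive.

\begin{theorem}\label{all}
The similarity degree of $\mc A_d$ is exactly $d$.
\end{theorem}
\begin{proof}
Let $\phi$ be a bounded unital homomorphism on $\mc A_d$, and let $T_{k,i}=\|\phi\|^{-1}\phi(e_{k-1,k}\otimes s_{k,i})$. These are contractions, and $\phi(e_{ab}\otimes x)=\|\phi\|^{b-a}x(T)$ for $x\in E_{ab}$. Hence $\|\phi\|_{\cb}\leq(d+1)^2\|\phi\|^d$, and the degree is at most $d$.

For the converse, let $c\geq1$, and choose an integer $n\geq c^{2d}$. Let $(f_{k,i})_{i=1}^n$ be the standard basis of $\mathbb C^n$ when $k$ is even, and the Fourier basis when $k$ is odd. Thus $|[f_{k,j},f_{k-1,i}]|=n^{-1/2}$ for all $i$ and $j$. Let $P_{k,i}$ be the orthogonal projection onto $\mathbb Cf_{k,i}$ for $i\leq n$, and zero for $i>n$. Define a unital homomorphism $\phi:\mc A_d\rightarrow\M_{d+1}\otimes\M_n$ by
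\[ \phi(e_{ab}\otimes x)=c^{b-a}e_{ab}\otimes x(P)\qquad(x\in E_{ab}). \]

We claim that $\|x(P)\|\leq n^{-1/2}\|x\|$ when $x\in E_{ab}$ and $b-a\geq2$. Fix a unit vector $\zeta\in\mathbb C^n$. For $i,j\leq n$, let $T_{b,j}=f_{b,j}\otimes\ol\zeta$, and define $T_{b-1,i}$ on the basis $(f_{b,j})_j$ by
\[ T_{b-1,i}f_{b,j}=n^{1/2}P_{b-1,i}P_{b,j}\zeta. \]
The square of the Hilbert--Schmidt norm of $T_{b-1,i}$ is $\sum_j|[\zeta,f_{b,j}]|^2=1$, so these operators are contractions. For all remaining indices, let $T_{k,i}=P_{k,i}$. Then $x(P)\zeta=n^{-1/2}x(T)\zeta$ for each product spanning $E_{ab}$, and hence for every $x\in E_{ab}$. This proves the claim. By the choice of $n$, it follows that $\|\phi\|\leq(d+1)^2c$.

Now let $\ol{P_{k,i}}$ be the entrywise conjugate of $P_{k,i}$, and set
\[ x=\prod_{k=1}^d\Big(\sum_{i=1}^n\ol{P_{k,i}}\otimes s_{k,i}\Big)\in\M_n(E_{0d}). \]
Each factor is an orthogonal direct sum of contractions, so $\|x\|\leq1$. The flat tensor $\sum_i\ol{f_{k,i}}\otimes f_{k,i}$ does not depend on $k$, and it is fixed by $\sum_i\ol{P_{k,i}}\otimes P_{k,i}$. It is therefore fixed by $x(P)$, and so $\|\phi\|_{\cb}\geq c^d$. As $c$ was arbitrary, no estimate $\|\phi\|_{\cb}\leq K\|\phi\|^\alpha$ can hold with $\alpha<d$.
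\end{proof}

The algebras $\mc A_d$ have a nilpotent ideal of codimension one. We have not determined which degrees occur for semisimple operator algebras, or for commutative ones.

\begin{thebibliography}{99}
\normalsize

\bibitem{ADJ} A. Anshu, V.\,K. Devabathini and R. Jain, Quantum communication using coherent rejection sampling, \emph{Phys. Rev. Lett.} 119 (2017), 120506.

\bibitem{Bun} J.\,W. Bunce, The similarity problem for representations of C$^*$-algebras, \emph{Proc. Amer. Math. Soc.} 81 (1981), 409--414.

\bibitem{C1} E. Christensen, On non self-adjoint representations of C$^*$-algebras, \emph{Amer. J. Math.} 103 (1981), 817--833.

\bibitem{C2} E. Christensen, Extensions of derivations II, \emph{Math. Scand.} 50 (1982), 111--122.

\bibitem{C3} E. Christensen, Finite von Neumann algebra factors with property $\Gamma$, \emph{J. Funct. Anal.} 186 (2001), 366--380.

\bibitem{Daws} M. Daws, Amenability of ultrapowers of Banach algebras, \emph{Proc. Edinb. Math. Soc.} 52 (2009), 307--338, with erratum.

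\bibitem{Dix} J. Dixmier, \emph{C$^*$-algebras}, North-Holland, 1977.

\bibitem{HaaSF} U. Haagerup, The standard form of von Neumann algebras, \emph{Math. Scand.} 37 (1975), 271--283.

\bibitem{Haa} U. Haagerup, Solution of the similarity problem for cyclic representations of C$^*$-algebras, \emph{Ann. of Math.} 118 (1983), 215--240.

\bibitem{JW} M. Johanesov\'a and W. Winter, The similarity problem for $\mc Z$-stable C$^*$-algebras, \emph{Bull. Lond. Math. Soc.} 44 (2012), 1215--1220.

\bibitem{Kad} R.\,V. Kadison, On the orthogonalization of operator representations, \emph{Amer. J. Math.} 77 (1955), 600--620.

\bibitem{Kir} E. Kirchberg, The derivation problem and the similarity problem are equivalent, \emph{J. Operator Theory} 36 (1996), 59--62.

\bibitem{OA} OpenAI, Kadison's similarity theorem through uniform derivation estimates, preprint, September 2026, \texttt{github.com/openai/math}.

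\bibitem{P1} G. Pisier, The similarity degree of an operator algebra, \emph{St. Petersburg Math. J.} 10 (1999), 103--146.

\bibitem{P2} G. Pisier, Remarks on the similarity degree of an operator algebra, \emph{Internat. J. Math.} 12 (2001), 403--414.

\bibitem{P3} G. Pisier, Similarity problems and length, \emph{Taiwanese J. Math.} 5 (2001), 1--17.

\bibitem{P4} G. Pisier, A similarity degree characterization of nuclear C$^*$-algebras, \emph{Publ. Res. Inst. Math. Sci.} 42 (2006), 691--704.

\bibitem{Popa} S. Popa, Free-independent sequences in type II$_1$ factors and related problems, \emph{Ast\'erisque} 232 (1995), 187--202.

\bibitem{PS} R.\,T. Powers and E. St{\o}rmer, Free states of the canonical anticommutation relations, \emph{Comm. Math. Phys.} 16 (1970), 1--33.

\bibitem{QS} W. Qian and J. Shen, Similarity degree of a class of C$^*$-algebras, \emph{Integral Equations Operator Theory} 84 (2016), 121--149.

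\bibitem{VDN} D.\,V. Voiculescu, K.\,J. Dykema and A. Nica, \emph{Free random variables}, CRM Monograph Series 1, American Mathematical Society, 1992.

\end{thebibliography}

\end{document}
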